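\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\def\A{\mathcal A}\def\B{\mathcal B}\def\F{\mathcal F}\def\J{\mathcal J}
\def\K{\mathcal K}\def\T{\mathcal T}\def\W{\mathcal W}
\def\IZ{\mathbb Z}\def\IE{\mathbb E}\def\ox{\otimes}\def\eps{\varepsilon}

\title[Baum--Connes and proper actions on $\ell^p$]{Failure of the Baum--Connes conjecture with coefficients for groups acting properly on $\ell^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19K35, 46L80, 20F06}
\keywords{Baum--Connes conjecture, $\ell^p$-spaces, ghost operators, small cancellation}

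\begin{document}

\begin{abstract}
Higson and Kasparov proved the Baum--Connes conjecture with coefficients for groups that act properly by affine isometries on a Hilbert space. We show that their theorem does not extend to $\ell^p$ for any $p>2$: for each such $p$, some finitely generated group acts properly by affine isometries on $\ell^p$ and fails the conjecture with coefficients. The group is neither exact nor $K$-amenable, although it satisfies the coarse Baum--Connes conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Proper affine isometric actions are one of the main tools for computing the $K$-theory of crossed products. For a countable group $G$ and a separable $G$-$C^*$-algebra $A$, there is an assembly map
$$\mu_A:K_*^{\rm top}(G;A)\to K_*(A\rtimes_rG).$$
The Baum--Connes conjecture with coefficients asserts that $\mu_A$ is an isomorphism for every $A$. N.~Higson and G.~Kasparov \cite{HK} proved it for a-T-menable groups, that is, for groups with a metrically proper affine isometric action on a Hilbert space.

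More groups act properly on $\ell^p$ when $p>2$. G.~Yu \cite{Yu} showed that every hyperbolic group does so for large $p$, and pointed to possible applications of proper actions on uniformly convex spaces in $K$-theory. Several later results support an $\ell^p$-version of the Higson--Kasparov theorem. V.~Lafforgue \cite{Laf} proved the conjecture with coefficients for hyperbolic groups. If $G$ merely embeds coarsely into $\ell^p$, then all the maps $\mu_A$ are injective by Kasparov and Yu \cite{KY}, and the coarse Baum--Connes conjecture holds for $G$ by J.~Wang, Z.~Xie, G.~Yu and B.~Zhu \cite{WXYZ}.

In the negative direction, Higson, Lafforgue and Skandalis \cite{HLS} disproved the conjecture with coefficients using the ghost projection of an expander. Their groups contain expanders in a weak sense, which rules out a proper action on any $L^p$-space. Counterexamples with trivial coefficients have recently appeared \cite{OAI}; we are not aware of a proper $L^p$-action for any of them. To our knowledge it has remained open whether a proper affine isometric action on $\ell^p$ implies the conjecture with coefficients. We show that it does not.

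\begin{Thm}\label{thm: main}
For every $p\in(2,\infty)$ there is a finitely generated group $G$ such that
\begin{itemize}
\item[(1)] $G$ admits a proper affine isometric action on $\ell^p$;
\item[(2)] $G$ does not satisfy the Baum--Connes conjecture with coefficients.
\end{itemize}
\end{Thm}

As in \cite{HLS}, the obstruction is the $K$-theory of ghosts. Since expanders cannot be placed inside $G$, we obtain a ghost projection by gluing two sequences of graphs at infinity. The proof has three parts.

\emph{1. Two incompatible energy estimates.} We consider two kinds of networks with the same local structure, in which some edges are long and others are short. In the first kind, the ground state energy of the long edges is at most a fixed multiple of that of the short edges. In the second kind, it is much larger (Proposition \ref{pro: bias}).

\emph{2. An action on $\ell^p$.} We realize both kinds in one graphical small cancellation group. Walls with infinitely many different amplitudes can be matched across all the relators. The amplitudes are $p$-summable but not square summable (Proposition \ref{pro: walling}).

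\emph{3. A ghost projection at infinity.} A representation that is a limit of both kinds obeys both estimates. This forces a spectral gap, and the resulting projection has a nonzero $K$-theory class. The conjecture predicts that the class is zero (Proposition \ref{pro: reduction}).

The geometric part builds on the $\IZ/2$-homology covers of Arzhantseva, Guentner and \v Spakula \cite{AGS}, and on the walls in small cancellation groups of Wise \cite{Wise}, Arzhantseva--Osajda \cite{AO} and Osajda \cite{Osa}. The closest earlier construction is Osajda's non-exact a-T-menable group \cite{Osa}. Trading the amplitude of a cocycle against its multiplicity is a discrete relative of the rescaling used by Marrakchi and de la Salle \cite{MS}.

We record two consequences.

\begin{Cor}\label{cor: sharp}
Let $1\le p<\infty$. The Baum--Connes conjecture with coefficients holds for all countable groups with a proper affine isometric action on $\ell^p$ if and only if $p\le2$. The same is true for $L^p[0,1]$.
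\end{Cor}

\begin{Cor}\label{cor: properties}
The group constructed for Theorem \ref{thm: main} is neither exact nor $K$-amenable. It satisfies the coarse Baum--Connes conjecture, all its assembly maps $\mu_A$ are injective, and at least one of them is not surjective.
\end{Cor}

Our coefficient algebras are nontrivial and our group depends on $p$, so the following questions remain.

\begin{Que}
\begin{itemize}
\item[1.] Can a group acting properly on $\ell^p$ fail the conjecture with trivial coefficients?
\item[2.] Can one group act properly on $\ell^p$ for every $p>2$ and fail the conjecture with coefficients?
\end{itemize}
\end{Que}

Section \ref{sec: prelim} contains general facts on ghosts, signed expanders and weighted walls. In Section \ref{sec: proof} we construct the group and prove Theorem \ref{thm: main} in four steps. The corollaries are proved in Section \ref{sec: applications}.

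\section{Ghosts, signed expanders and weighted walls}\label{sec: prelim}

\subsection{Reduction to a ghost projection}

Call a countable group $G$ \emph{$K$-exact} if, for every exact sequence $0\to I\to A\to B\to0$ of separable $G$-$C^*$-algebras, the inclusion
$$I\rtimes_rG\to\ker(A\rtimes_rG\to B\rtimes_rG)$$
is a $K$-isomorphism, i.e., induces an isomorphism in $K$-theory. We refer to \cite{Exel} for Fell bundles. A topologically graded $C^*$-algebra, with bundle $\B$ and expectation $\IE$ onto the unit fibre, maps canonically onto $C^*_r(\B)$. The kernel of this map is $\{x:\IE(x^*x)=0\}$.

\begin{Lem}\label{lem: K-exact}
If $G$ satisfies the Baum--Connes conjecture with coefficients, then $G$ is $K$-exact. If $G$ is $K$-exact and $\J$ is an ideal in a separable Fell bundle $\B$ over $G$, then
$C^*_r(\J)\to\ker(C^*_r(\B)\to C^*_r(\B/\J))$ is a $K$-isomorphism.
\end{Lem}

\begin{proof}
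The first assertion is the observation behind \cite{HLS}. The functor $K^{\rm top}_*(G;\cdot)$ is homotopy invariant and has six-term exact sequences \cite{CE}. It therefore inverts the inclusion of $I$ into the mapping cone of $A\to B$. Reduced crossed products commute with mapping cones, and the kernel of a surjection has the same $K$-theory as its mapping cone.

For the second assertion, let $k(\B)$ be the closed span of the spaces $B_{g^{-1}h}\ox e_{g,h}$, with $G$ translating the matrix units $e_{g,h}$. There is a natural isomorphism $k(\B)\rtimes_rG\cong C^*_r(\B)\ox\K(\ell^2G)$. The functor $k$ is exact, as one checks on the corners indexed by finite subsets of $G$.
\end{proof}

Let $\F=\bigoplus_g\F_g$ be a $G$-graded $*$-algebra of countable dimension. Let $\sigma_{n,i}$, for $n\ge1$ and $i=1,2$, be representations of $\F$ with $\sup_{n,i}\|\sigma_{n,i}(x)\|<\infty$ for each $x$. Put
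$$\tilde\sigma_{n,i}(x)=\sum_g\sigma_{n,i}(x_g)\ox\lambda_G(g),\qquad \|x\|_i=\limsup_n\|\tilde\sigma_{n,i}(x)\|,$$
where $\lambda_G$ is the regular representation. Let $E_1$, $E_2$ and $E$ be the Hausdorff completions of $\F$ for $\|\cdot\|_1$, $\|\cdot\|_2$ and their maximum. Set $I_i=\ker(E\to E_i)$, and let
$$E_0=E/(I_1+I_2)$$
be the largest common quotient of $E_1$ and $E_2$. The map $\IE(x)=x_e$ is contractive for all three seminorms, so $E$, $E_1$ and $E_2$ are topologically graded. We call $x\in E$ a \emph{ghost} if $\IE(x^*x)=0$.

\begin{Pro}\label{pro: reduction}
If $G$ is $K$-exact, then every projection in $E_0$ that is the image of a ghost has zero class in $K_0(E_0)$.
\end{Pro}

\begin{proof}
Let $\B,\B_1,\B_2$ be the bundles of $E,E_1,E_2$, and let $R,R_1,R_2$ be their reduced algebras. Let $C_{n,i}$ be the closure of $\tilde\sigma_{n,i}(\F)$, and let $C\subseteq\prod C_{n,i}$ be generated by $\F$ and $\bigoplus C_{n,i}$. Both $C$ and $\bigoplus C_{n,i}$ are graded with faithful expectations, so they are the reduced algebras of their bundles. The quotient algebra is $E$ and the quotient bundle is $\B$. By Lemma \ref{lem: K-exact}, $\ker(E\to R)$ has zero $K$-theory. Thus $E\to R$ is a $K$-isomorphism, and likewise so are $E_i\to R_i$ for $i=1,2$.

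The ideal $\J=\ker(\B\to\B_1)$ maps isometrically onto an ideal of $\B_2$. Put $R_0=C^*_r(\B_2/\J)$. The map $E\to R_0$ factors through both $R_1$ and $R_2$, hence through $E_0$. Consider
$$I_1\to\ker(R\to R_1)\to\ker(R_2\to R_0).$$
The first arrow is a $K$-isomorphism by the five lemma. So is the second, because $C^*_r(\J)$ maps to both kernels by $K$-isomorphisms. Since $I_1\cong\ker(E_2\to E_0)$, the five lemma shows that $E_0\to R_0$ is a $K$-isomorphism. Ghosts vanish in $R$, hence in $R_0$.
\end{proof}

We will detect our projection with the next lemma. The isometry in its proof is adapted from Ozawa's work on wreath products \cite{Oz}.

\begin{Lem}\label{lem: Bernoulli}
Let $\Gamma$ be a finitely generated nonabelian free group, and let $\Omega=\Sigma^\Gamma$ be a Bernoulli shift with a nontrivial finite base. There is a $C^*$-algebra $\T$ on $L^2(\Omega)$, containing $C(\Omega)$, the shifts and the compact operators $\K$, such that:
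\begin{itemize}
\item[(1)] the representation of $C(\Omega)\rtimes\Gamma$ in $\T/\K$ factors through $C(\Omega)\rtimes_r\Gamma$;
\item[(2)] the map $K_0(\K)\to K_0(\T)$ is injective.
\end{itemize}
\end{Lem}

\begin{proof}
Let $d=\dim L^2(\Sigma)\ge2$. An orthonormal basis of $L^2(\Sigma)$ starting with the constant $1$ gives a basis $(\delta_\sigma)$ of $L^2(\Omega)$, indexed by the finitely supported maps $\sigma:\Gamma\to\{0,\dots,d-1\}$. Let $\T$ be generated by $\K$, the shifts and the UHF algebra $\mathcal U=\bigotimes_\Gamma M_d$.

For $\sigma\ne0$, let $\zeta_\sigma$ be the probability measure on the support of $\sigma$ with weights proportional to $1+|x|$. Choose $\zeta_0$ arbitrarily. As $\sigma$ leaves every finite set, the average of $|x|$ over its support tends to infinity. Hence $\|\zeta_{s\sigma}-s\zeta_\sigma\|_1\to0$ for each $s\in\Gamma$, and changing $\sigma$ at the identity changes $\zeta_\sigma$ by $o(1)$. Define an isometry by $J\delta_\sigma=\delta_\sigma\ox\zeta_\sigma^{1/2}$. Modulo compact operators, it intertwines $s$ with $s\ox\lambda_\Gamma(s)$, and $a\in\mathcal U$ with $a\ox1$.

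It follows that $\T/\K$ is a quotient of $\mathcal U\rtimes_r\Gamma$. An outer action on a simple $C^*$-algebra has a simple reduced crossed product \cite{Kis}, so $\T/\K=\mathcal U\rtimes_r\Gamma$. This proves (1). The Pimsner--Voiculescu sequence for free groups \cite{PV} gives $K_1(\T/\K)\cong\IZ[1/d]^{\operatorname{rank}\Gamma}$. This group has no nonzero homomorphism to $\IZ$, so the index map vanishes. This proves (2).
\end{proof}

\subsection{Signed expanders}

Let $P$ be a self-adjoint Markov operator on a probability space. We say that $P$ has \emph{gap} $\gamma$ if its norm on the orthogonal complement of the constants is at most $1-\gamma$. A real self-adjoint operator $Q$ is \emph{dominated} by $P$ if $|Qv|\le P|v|$ for all $v$. Its \emph{ground state energy} is $\lambda(Q)=1-\max\operatorname{spec}Q$.

\begin{Lem}\label{lem: signed}
Let $P$ have gap $\gamma>0$, and let $Q,Q'$ be dominated by $P$.
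\begin{itemize}
\item[(1)] The spectral subspace of $Q$ for $(1-\gamma/6,1]$ has dimension at most one.
\item[(2)] On a finite space, if $\gamma\ge1/2$, some $\{\pm1\}$-valued function $s$ satisfies $\langle(1-Q)s,s\rangle\le15\lambda(Q)$.
\item[(3)] Let $f\in C[-1,1]$ have support in $(1-\gamma/6,1]$. Suppose that $Q-Q'=\chi(Q-Q')\chi$, where $\chi$ is the indicator of a set of measure at most $\eta$. Then $\|f(Q)-f(Q')\|\to0$ as $\eta\to0$, at a rate depending only on $f$ and $\gamma$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $v$ be a real unit vector with $\langle(1-Q)v,v\rangle=\delta$. Since $\langle Qv,v\rangle\le\langle P|v|,|v|\rangle$, we have
\begin{equation}\label{eq: flat}
\langle|v|,1\rangle^2\ge1-\delta/\gamma,\qquad \big\||v|-1\big\|^2\le2\delta/\gamma.
\end{equation}

(1) Suppose that $v,w$ are real orthonormal vectors in this subspace. Then $\langle|v\cos t+w\sin t|,1\rangle\ge\sqrt{5/6}$ for all $t$. But the average over $t$ is $\frac2\pi\langle\sqrt{v^2+w^2},1\rangle\le\sqrt8/\pi<\sqrt{5/6}$.

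(2) Let $s$ be the sign of a top unit eigenvector $v$, chosen arbitrarily where $v=0$. Then $\|s-v\|^2\le4\lambda(Q)$. Since $0\le1-Q\le2$, we get $\langle(1-Q)s,s\rangle\le(1+2\sqrt2)^2\lambda(Q)\le15\lambda(Q)$.

(3) Let $v$ be a unit eigenvector of $Q$ with eigenvalue $\mu>1-\gamma/6$. Then $|v|\le\mu^{-t}P^t|v|$ for every $t\in\mathbb N$, so
$$\|\chi v\|\le\mu^{-t}\big(\sqrt\eta+(1-\gamma)^t\big).$$
Choosing first $t$ and then $\eta$, we see that $\|Q'v-\mu v\|$ is uniformly small. Hence $(g(Q')-g(Q))v$ is small for each fixed continuous $g$. The same holds with $Q$ and $Q'$ exchanged. Take $g$ real, supported in $(1-\gamma/6,1]$, with $gf=f$. By (1),
$f(Q)=g(Q)f(Q)\approx g(Q')f(Q)\approx g(Q')f(Q')=f(Q')$.
\end{proof}

\subsection{Weighted walls in small cancellation groups}

Let $(X_\alpha)$ be a sequence of finite graphs, not necessarily connected, whose directed edges are labelled by a finite alphabet. Assume that reduced paths have reduced labels. Let $D_\alpha$ be a group acting freely on $X_\alpha$ by label-preserving automorphisms, and let $k_\alpha\to\infty$ be positive integers. We assume:
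\begin{itemize}
\item[(SC)] The girth of $X_\alpha$ is at least $20k_\alpha$. If a reduced path of length $k_\alpha$ in $X_\alpha$ has the same label as a path in $X_\beta$, then $\alpha=\beta$ and the two paths differ by an element of $D_\alpha$.
\end{itemize}
Let $G$ be generated by the alphabet, with the labels of all closed paths as relations. Condition (SC) implies the graphical small cancellation condition $Gr'(1/20)$. We use two standard consequences; see \cite[Section 2]{GS} and the diagram argument in \cite[Section V.4]{LS}.

First, a label-preserving map from a component of $X_\alpha$ to the Cayley graph is an isometric embedding with convex image. If the component contains a cycle, we call the image $R$ a \emph{relator} and write $k(R)=k_\alpha$. By (SC), the intersection of distinct relators $R,R'$ has diameter less than $\min\{k(R),k(R')\}$.

Second, Greendlinger's lemma holds. Every nonempty cyclically reduced closed path in the Cayley graph has a subpath $u$, in the cyclic sense, that makes up more than $17/20$ of a simple cycle in some relator $R$. We use this in the following form:
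\begin{itemize}
\item[(G)] $u$ cannot be written as $u_1u_2u_3$ with $u_2$ geodesic and $|u_1|+|u_3|\le6k(R)$.
\end{itemize}
Indeed, if the cycle has length $l$, the ends of $u$ are at distance less than $3l/20$. Such a decomposition would put them at distance at least $|u|-12k(R)>5l/20$.

A \emph{chain} is a sequence of relators $R_1,\dots,R_n$ with $R_i\ne R_{i+1}$, together with edges $e_i\subseteq R_i\cap R_{i+1}$ such that $d(e_{i-1},e_i)\ge10k(R_i)$ for $1<i<n$.

\begin{Lem}\label{lem: chain}
In a chain, nonconsecutive relators are disjoint, and the union of the relators is convex.
\end{Lem}

\begin{proof}
Take a shortest chain with $n\ge3$ and $R_1\cap R_n\ne\emptyset$. Then $R_1\cap R_2\cap R_n$ and $R_1\cap R_{n-1}\cap R_n$ are empty. For $n>3$ this follows from minimality. For $n=3$, a common point would lie within $k(R_2)$ of both $e_1$ and $e_2$. In particular, all the $R_i$ are distinct.

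Choose a shortest closed path $c_1\cdots c_n$ with $c_i\subseteq R_i$. Its sides are nontrivial geodesics, it is cyclically reduced, and $|c_i|\ge8k(R_i)$ for $1<i<n$. Take $u\subseteq R$ as in (G). If $R_j\ne R$, then $R$ meets $c_j$ in a subpath shorter than both $k(R)$ and $k(R_j)$; call such subpaths \emph{short}. So $u$ contains no whole side $c_j$ with $1<j<n$ and $R_j\ne R$.

If $u$ has no edge in a side $c_i$ with $R_i=R$, it consists of at most four short subpaths. Suppose instead that it has an edge in such a side. It cannot contain the whole complement of $c_i$. This is clear unless $n=3$ and $i=2$, and in that case $c_3c_1$ would be shorter than the geodesic $c_2$. Thus $u$ is a subpath of $c_i$ with at most three short subpaths at each end. Both cases contradict (G), which proves disjointness.

Now let $N$ be the union of a chain, and suppose that it is not convex. Choose a nontrivial geodesic $\gamma$ meeting $N$ exactly in its endpoints. Let $c$ be a shortest path in $N$ between them, and apply (G) to $c\gamma^{-1}$. If $R$ belongs to the chain, then $u\subseteq c$ is geodesic, a contradiction.

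Otherwise $R$ cannot meet both $R_{i-1}\cap R_i$ and $R_i\cap R_{i+1}$, since that would give $d(e_{i-1},e_i)<3k(R_i)$. Each component of $R\cap N$ therefore lies in two consecutive relators, and every subpath of $c$ in $R$ is shorter than $2k(R)$. By (G), $u$ must contain all of $c$. Then $R$ contains $\gamma$ by convexity, and $c\gamma^{-1}$ is a cycle in $R$ shorter than $4k(R)$. This contradicts (SC).
\end{proof}

\begin{Def}\label{def: walling}
Fix a countable family $(a_i)_{i\in I}$ of positive \emph{amplitudes} and constants $C\ge10$, $a>0$. A \emph{weighted walling} is a $D_\alpha$-invariant partition of $\operatorname{Edges}(X_\alpha)\times I$, for each $\alpha$, into \emph{local walls}. Each local wall $w$ comes with a real function $f_w$ on the vertices of $X_\alpha$, given up to sign and depending equivariantly on $w$. We require:
\begin{itemize}
\item[(W0)] For each edge $e$, the wall $w$ contains at most one pair $(e,i)$. If it contains one, then $|df_w(e)|=a_i$; otherwise $df_w(e)=0$.
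\item[(W1)] Distinct edges of a local wall are at distance at least $(C+1)k_\alpha$.
\item[(W2)] Suppose that $x,y$ lie in one component and $d(x,y)\ge Ck_\alpha$. Then at least $k_\alpha$ local walls satisfy $|f_w(x)-f_w(y)|\ge a$ and have no edge within distance $k_\alpha$ of $x$ or $y$.
\end{itemize}
\end{Def}

The following is a weighted version of the properness criteria of \cite{AO,Osa}.

\begin{Pro}\label{pro: action}
If there is a weighted walling with $\sum_ia_i^p<\infty$, then $G$ has a proper affine isometric action on $\ell^p$ whose linear part permutes the coordinates.
\end{Pro}

\begin{proof}
By (SC) and equivariance, the local walls transfer unambiguously to each relator. They generate a $G$-invariant equivalence relation on the pairs $(e,i)$, where $e$ is an edge of the Cayley graph. Call its classes \emph{walls}.

Consider the incidence graph between pairs and local walls in relators. A reduced path in it, from $(e_0,i_0)$ to $(e_n,i_n)$, gives a chain $R_1,\dots,R_n$ by (W1). If a relator $R$ contains both $e_0$ and $e_n$, then $n=1$ and $R=R_1$. Indeed, add $R$ at each end of the chain where it is not already present, and apply Lemma \ref{lem: chain}.

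It follows that the incidence graph is a forest. Moreover, a wall contains each edge at most once and meets each relator in at most one local wall. The signs of the cochains $df_w$ in a wall can therefore be chosen compatibly, in exactly two ways. Each choice gives a $1$-cochain $\omega$ on the Cayley graph, with $|\omega(e)|=a_i$ on the pairs $(e,i)$ of the wall and zero elsewhere. It is exact on every relator, hence exact.

Let $\W$ be the countable $G$-set of walls with a choice of sign, and put $b(g)(\omega)=\int_1^g\omega$. Every edge satisfies $\sum_{\W}|\omega(e)|^p=2\sum_ia_i^p$. So $b$ is a cocycle with values in $\ell^p(\W)$.

To prove properness, let $\gamma$ be a geodesic from $1$ to $g$. Call a relator $R$ \emph{long} if the segment $R\cap\gamma$ has length at least $Ck(R)$. Call an edge of $\gamma$ \emph{free} if it lies in no long relator.

Suppose that a wall contains two edges $e,e'$ of $\gamma$, joined by the chain $R_1,\dots,R_n$. We claim that $R_1$ is long. For $n=1$ this is (W1). For $n\ge2$, Lemma \ref{lem: chain} shows that $\gamma$, on its way from $e$ to $e'$, leaves $R_1$ at a point of $R_1\cap R_2$. This point is within $k(R_1)$ of another edge of the local wall through $e$, and (W1) applies again. Thus a wall through a free edge meets $\gamma$ only once.

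Next let $R$ be long, let $x,y$ be the ends of $R\cap\gamma$, and take a local wall given by (W2). Its wall meets $\gamma$ only inside $R$. Otherwise there is a chain $R=R_1,R_2,\dots$ from this local wall to an edge of $\gamma$ outside $R$. By Lemma \ref{lem: chain}, $x$ or $y$ then lies in $R_1\cap R_2$, within $k(R)$ of an edge of the local wall. This is excluded by (W2).

The walls obtained from distinct long relators are distinct. Indeed, the two segments can overlap only within $k(R)$ of an end of $R\cap\gamma$. Fixing $i_0\in I$, we conclude that
$$\|b(g)\|_p^p\ge a_{i_0}^p\,\#\{\text{free edges}\}+a^p\sum_{R\text{ long}}k(R).$$
A bound on the right side bounds the number of free edges and the number of long relators. Since $k_\alpha\to\infty$, it also bounds the diameters of the long relators. Hence it bounds $|g|$.
\end{proof}

\section{The construction and the proof of the main theorem}\label{sec: proof}

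Fix $p>2$. For an even integer $r\ge2$, put
$$m=4r^2,\qquad L=10^7m,\qquad\Lambda=2L+2.$$
Since $\Lambda=O(r^2)$, we can fix $r$ so large that
\begin{equation}\label{eq: p}
\Lambda<r^p.
\end{equation}

\subsection{Step 1. Two kinds of networks}

Let $S$ be a set of $50$ letters, let $c$ be one more letter, and put $\A=S\cup\{c\}$. Let $Y$ be the directed graph with vertices $0,\dots,m$ and the following edges: a loop $s_j$ at $j$ for each $s\in S$ and $0\le j\le m$, and a \emph{connector} $c_j$ from $j-1$ to $j$ for $1\le j\le m$. Let $T$ be its universal cover and $\Gamma$ its fundamental group.

A \emph{network} is a probability space $\Omega$ with a measure-preserving bijection $\varphi_y$ for each edge $y$ of $Y$. Its vertex space is $\Omega\times\{0,\dots,m\}$, with the product probability measure. If $y$ goes from $j$ to $j'$, an edge of type $y$ joins $(\omega,j)$ to $(\varphi_y\omega,j')$. We call $\Omega\times\{j\}$ the $j$th \emph{layer}.

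For example, put independent finite random variables on the edges of $T$, with laws depending only on the type of the edge. The sample space is a Bernoulli shift of $\Gamma$. Letting loops act by shifts and connectors by the identity, we obtain a \emph{Bernoulli network}.

Given a measurable signing of the edges of a network, define
$$A_j=\tfrac1{100}\,(\text{signed adjacency operator of layer }j),\qquad M=1-\tfrac1{204}(\deg-\operatorname{Adj}).$$
Here $\operatorname{Adj}$ is the full signed adjacency operator, $\deg\le102$ is the degree in $Y$, and $A_j$ is zero off layer $j$. These operators are dominated by their unsigned versions.

Call the network \emph{expanding} if each unsigned $A_j$ has gap $1/2$ on its layer. In that case the unsigned $M$ has a gap $\gamma>0$ depending only on $m$. Indeed $M\ge0$, the loops control the variance within each layer, and the connectors control the differences between the means of the layers.

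We assign words in $\A$ to edges according to their type:
\begin{equation}\label{eq: words}
s_0\mapsto s\,u\,s,\qquad s_j\mapsto ss\quad(j\ge1),\qquad c_j\mapsto cc.
\end{equation}
Here $u$ is a uniformly random positive word of length $2L$, chosen independently for each edge. All these words have even length at most $\Lambda$. Reduced paths read reduced words.

\smallskip
\noindent\emph{The first kind.} Take permutations $(\rho_s)_{s\in S}$ and $\tau_1,\dots,\tau_m$ of $[N]=\{1,\dots,N\}$. Put $\Omega=[N]$, $\varphi_{s_j}=\rho_s$ and $\varphi_{c_j}=\tau_j$. All the layers are copies of one graph, and we assume that the network is expanding. A signing is \emph{admissible} if the sign of each edge in layer $0$ is the product of the signs of its copies in layers $1,\dots,m$.

\smallskip
\noindent\emph{The second kind.} Take a right action of the free group $F(\A)$ on $[N]$, with Schreier graph $V$. Assume that, on functions of mean zero,
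\begin{equation}\label{eq: V}
\Big\|\tfrac1{51}\sum_{t\in\A}t\Big\|\le\tfrac12,\qquad\Big\|\tfrac1{100}\sum_{s\in S}(s^2+s^{-2})\Big\|\le\tfrac14.
\end{equation}
Let $\Omega'$ be a Bernoulli network whose variables include the words \eqref{eq: words}. Write $w_y(\omega)$ for the word on the edge of type $y$ starting at $\omega$. Put
$$\Omega=\Omega'\times[N],\qquad\varphi_y(\omega,x)=(\varphi_y\omega,\ x\cdot w_y(\omega)).$$
Each edge of this network traces a path in $V$. A signing is \emph{admissible} if it is obtained from a signing of $V$ by multiplying along these paths.

\begin{Lem}\label{lem: second}
A network of the second kind is expanding. For an admissible signing, write $\lambda_j=\lambda(A_j)$. If $\lambda_0\le1/48$, then
$$\lambda_j\le\frac{15000}L\lambda_0\quad(1\le j\le m),\qquad\lambda(M)\le\frac{15000\Lambda^2}L\lambda_0.$$
\end{Lem}

\begin{proof}
The signing of $V$ gives a representation $\pi$ of $F(\A)$ by signed permutations. On $L^2(\Omega';\ell^2[N])$ we have $A_j=\frac1{100}\sum_{t\in S^{\pm1}}U_t$. Here $U_t$ is the shift in direction $t$ followed by $\pi(w_t)$, and $w_t$ is the word read along the edge leaving the root in that direction. Let $\Pi$ be integration over $\Omega'$. We first show, by an argument of Haagerup's type, that
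\begin{equation}\label{eq: pingpong}
\|A_j-\Pi A_j\Pi\|\le1/5.
\end{equation}

Since $F(S)$ acts freely on the edges of $T$, we can regroup the variables so that they are indexed by the edges of the $100$-regular tree of layer $j$. Then $L^2$ is the orthogonal sum of subspaces indexed by finite sets $F$ of edges. The subspace for $F$ consists of the functions that depend only on the variables in $F$ and have mean zero in each of them.

Let $P_t$ project onto the sum over the nonempty $F$ whose edges farthest from the root all lie in direction $t$. These projections are mutually orthogonal. The operator $U_t$ moves the root across an edge $e$ and can alter $F$ only at $e$. If $F\setminus\{e\}$ is nonempty, then from at least one end of $e$, all its farthest edges lie beyond $e$. If $F=\{e\}$, then from either end its farthest edge lies in the direction of $e$. Therefore
$$(1-P_t)U_t(1-P_{t^{-1}})=\Pi U_t\Pi.$$
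Thus $U_t-\Pi U_t\Pi=P_tU_t+(1-P_t)U_tP_{t^{-1}}$. By orthogonality, the sum over $t$ of either term has norm at most $10$. This proves \eqref{eq: pingpong}.

For the trivial signing, \eqref{eq: V} gives $\|\Pi A_j\Pi\|\le1/4$ on functions of mean zero. So the network is expanding.

Now put $\Phi=\frac1{51}\sum_{t\in\A}\pi(t)$ and $\delta=1-\|\Phi^2\|$. The mean of $\pi(sus)$ is $\pi(s)\Phi^{2L}\pi(s)$, so
$$\|\Pi A_0\Pi\|\le(1-\delta)^L\le1-\tfrac12\min\{L\delta,1\}.$$
Write $v=v_0+v_1$ with $v_0=\Pi v$, and let $\mathcal E=\langle(1-A_0)v_0,v_0\rangle$. The $100$ words at the root are independent. Hence
$$\|(1-\Pi)A_0v_0\|^2\le10^{-4}\sum_t\|\pi(w_t)v_0-v_0\|^2=\mathcal E/50.$$
Together with \eqref{eq: pingpong}, this gives
$$\langle(1-A_0)v,v\rangle\ge\mathcal E-2\sqrt{\mathcal E/50}\,\|v_1\|+\tfrac45\|v_1\|^2\ge\tfrac9{10}\mathcal E+\tfrac35\|v_1\|^2.$$
So $\lambda_0\ge\frac9{20}\min\{L\delta,1\}$, and the hypothesis yields $\delta\le3\lambda_0/L<1/26$.

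Choose a real unit vector $x$ with $\|\Phi^2x\|=1-\delta$, and put $y=\Phi x$. The quadratic form of $1-\Phi^*\Phi$ is at most $2\delta$ on both $x$ and $y$. By \eqref{eq: V} and Lemma \ref{lem: signed}(1), $\Phi^*\Phi$ has only one eigenvalue above $11/12$. So $x$ and $y$ lie within $\sqrt{24\delta}$ of one line. Their components along it have lengths in $[1-26\delta,1]$, and hence $\|y\mp x\|\le36\sqrt\delta$ for one choice of sign.

Also $\sum_{t\in\A}\|\pi(t)x-y\|^2=51(1-\|y\|^2)\le102\delta$. Thus $\|\pi(t)x\mp x\|\le50\sqrt\delta$, with the same sign for all $t$. It follows that $\|\pi(w)x-x\|\le50|w|\sqrt\delta$ for every word $w$ of even length. Using $x$ as a test vector on one layer, or on all layers, gives $\lambda_j\le5000\delta$ for $j\ge1$ and $\lambda(M)\le5000\Lambda^2\delta$.
\end{proof}

Fix a real continuous function $g$ supported in $(11/12,1]$, with $g(t)=1-t$ on $[47/48,1]$. Put
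$$H=g(A_0)-60\sum_{j=1}^mg(A_j).$$
For $\eps>0$, choose a continuous $f:[-1,1]\to[0,1]$ that is supported in $[1-\eps,1]$ and equals $1$ on $[1-\eps/2,1]$. Put $h=f(M)$.

\begin{Pro}\label{pro: bias}
For all sufficiently small $\eps>0$ there is $c_0>0$ such that, for every $N$ and every admissible signing,
$$hHh\le0\quad\text{in the first kind},\qquad hHh\ge c_0\,h(1-M)h\quad\text{in the second kind}.$$
The constants depend only on $m$.
\end{Pro}

\begin{proof}
Take $\eps<\gamma/6$. If $h\ne0$, it is a multiple of the projection onto the top unit eigenvector $\psi$ of $M$, and $\lambda(M)\le\eps$. By \eqref{eq: flat}, the restriction $\psi_j$ of $\psi$ to layer $j$ has squared norm close to $1/(m+1)$. Also $\langle(1-A_j)\psi_j,\psi_j\rangle\le3\eps$. For small $\eps$, Lemma \ref{lem: signed}(1) therefore gives $\lambda_j\le1/48$ and
$$\frac{\lambda_j}{2(m+1)}\le\langle g(A_j)\psi,\psi\rangle\le\frac{2\lambda_j}{m+1}.$$

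Consider the first kind. For a sign function $s$ on a layer, $\langle(1-A_j)s,s\rangle$ is twice the fraction of edges $xx'$ whose sign differs from $s(x)s(x')$. Take the functions given by Lemma \ref{lem: signed}(2) on layers $1,\dots,m$, and use their product on layer $0$. Admissibility gives $\lambda_0\le15\sum_{j\ge1}\lambda_j$. Hence $\langle H\psi,\psi\rangle\le0$.

In the second kind, Lemma \ref{lem: second} gives
$$\langle H\psi,\psi\rangle\ge\frac{\lambda_0}{m+1}\Big(\frac12-\frac{120\cdot15000\,m}{L}\Big)\ge\frac{\lambda_0}{4(m+1)}\ge c_0\lambda(M).\qedhere$$
\end{proof}

Let $M_T$ be the unsigned operator $M$ on $\ell^2(T)$. Since $T$ is nonamenable, $\|M_T\|<1$. We fix $\eps$ as in Proposition \ref{pro: bias}, with $\|M_T\|<1-\eps$.

To \emph{erase} an edge means to replace its adjacency entry by zero, leaving $\deg$ unchanged. By Lemma \ref{lem: signed}(3), we can fix $\eta\in(0,\eps/4)$ with the following property. If the erased edges of each type have measure at most $\eta$, then
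\begin{equation}\label{eq: robust}
hHh\le\frac{c_0\eps}{10}\quad\text{(first kind)},\qquad c_0\,h(1-M)h\le hHh+\frac{c_0\eps}{10}\quad\text{(second kind)}.
\end{equation}

\subsection{Step 2. Construction of the group}

Put $d=50+m$ and $\beta=(40\Lambda\log2d)^{-1}$. Fix an integer $q$ with $q^{1/2}\ge102\,e^{3/\beta}$. The generators of $G$ will be the pairs in $\A\times[q]$, whose second coordinate we call the \emph{colour}.

We work in stages. At stage $n$ we choose a large $N$ and set $k=k_n=\lceil\beta\log N\rceil$, with $k_n>k_{n-1}$ and $k_n\ge2$. Finitely many labels have been \emph{forbidden} at the earlier stages.

Choose all the permutations in Step 1 independently and uniformly. Let $Z$ be the resulting finite network of the first kind. Let $\Theta$ be the Schreier graph of the permutations $\rho_s,\tau_j$ on $[N]$. Forgetting the layer is an immersion $Z\to\Theta$. Over each $\rho$-edge lie $m+1$ edges, and over each $\tau$-edge lies one connector.

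Assign the random words \eqref{eq: words} to the edges of $Z$, and subdivide accordingly to obtain a graph $U$ labelled by $\A$. Give the edges of $U$ and $V$ independent uniform colours. Let $\nu=O(N)$ be the number of vertices of $U\sqcup V$. With probability tending to one as $N\to\infty$:
\begin{itemize}
\item[(i)] $Z$ is expanding and $V$ satisfies \eqref{eq: V};
\item[(ii)] only $o(N)$ edges of $\Theta$ and $V$ lie on cycles of length at most $20\Lambda k$;
\item[(iii)] distinct simple paths of length $k$ in $U\sqcup V$ have distinct coloured labels.
\end{itemize}

For (i) we use the theorem of Bordenave and Collins \cite{BC}. It says that the norm of a fixed $*$-polynomial in independent uniform permutations, on functions of mean zero, converges in probability to its norm in the regular representation of the free group. The relevant limits are $2\sqrt{99}/100<1/4$ and $2\sqrt{50}/51<1/2$.

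For (ii), a reduced word of length $l$ fixes a given point with probability at most $l^2/(N-l)$. There are $O(\sqrt N)$ words of length at most $20\Lambda k$.

For (iii), take two distinct simple paths with the same letters. They have different edges in each position. Equality of their colours is a system of $k$ equations in which each variable occurs at most twice, so it has probability at most $q^{-k/2}$. The union bound is $\nu^2102^kq^{-k/2}=O(1/N)$.

Call an edge of $U$ or $V$ \emph{bad} if it lies on a reduced path with a forbidden label. Remove from $V$ its bad edges and the edges in (ii). Remove from $\Theta$ the edges in (ii) and the edges over which $U$ has a bad edge. Finally, remove everything over the removed edges of $\Theta$ from $Z$ and $U$. Denote the results by $V^\circ,\Theta^\circ,Z^\circ,U^\circ$. At all later stages, forbid the labels of the reduced paths of length $k$ in $U^\circ\sqcup V^\circ$.

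In a tree immersed in the Cayley tree of $F(\A)$ and coloured independently, these new labels make a given edge bad with probability at most $2k\,102^k\nu q^{-k}$. We take $N$ so large that
\begin{equation}\label{eq: rare}
2k\,102^k\nu q^{-k}\le\frac{2^{-n}\eta}{4(\Lambda+m)}.
\end{equation}

Every edge of either network now carries a coloured word. We erase the edges whose paths in $U$ or $V$ have lost an edge. We also erase some further edges, so that the two networks have the same local statistics.

\begin{Lem}\label{lem: statistics}
There is a Bernoulli network $\Omega_n$, independent of $N$, whose coloured words and erasures are finite-range functions of its variables, and whose erased edges of each type have measure at most $\eta/2$. After adding independent variables and further erasures, both networks converge locally to $\Omega_n$ in probability as $N\to\infty$, jointly with all its variables.
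\end{Lem}

\begin{proof}
Pull the data back to $T$. For the first kind, $T$ embeds in the universal cover of $\Theta$. Whether an edge is erased because of badness depends on a bounded neighbourhood there. Besides the coloured words on $T$, it involves the words and colours on the other copies of the edges of $T$, and those over the trees of bounded depth hanging off $T$. Attach each of these extra variables to a nearest edge of $T$, by a fixed equivariant rule. Call them the \emph{first auxiliary variables}.

For the second kind, the subdivided tree $T$ embeds in the universal cover of $V$. Badness involves the colours on $T$ and those on the trees of bounded depth hanging off it. The number of the latter near an edge does not depend on its word. Listed in a fixed order, they form the \emph{second auxiliary variables}.

Let each edge of $T$ in $\Omega_n$ carry its word, its colours and both sets of auxiliary variables, all independent. Erase an edge if either of the two badness rules erases it. The two rules together inspect at most $2(\Lambda+m)$ edges for badness, so \eqref{eq: rare} gives the bound $\eta/2$.

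On $Z$, sample the second auxiliary variables afresh and apply the second rule as well. In the second kind, include the first auxiliary variables in $\Omega'$ and apply the first rule as well. Bounded neighbourhoods in $\Theta$ and $V$ are trees at all but $o(N)$ vertices, and the erasures due to (ii) have measure $o(1)$. The variables seen in disjoint neighbourhoods are independent. Chebyshev's inequality now gives convergence of the frequency of every finite pattern.
\end{proof}

Let $\F$ be the free $*$-algebra on self-adjoint symbols $e_0,\dots,e_m$ and on symbols $u_{y,w}$, where $y$ is an edge of $Y$ and $w$ is a coloured word of length at most $\Lambda$. It acts on $L^2$ of the vertex space of each labelled network. The symbol $e_j$ is the projection onto layer $j$. If $y$ goes from $j$ to $j'$, then $u_{y,w}\xi$ is supported on layer $j$, and
$$(u_{y,w}\xi)(\omega,j)=\begin{cases}\xi(\varphi_y\omega,j')&\text{if this edge has label $w$ and is not erased},\\0&\text{otherwise.}\end{cases}$$
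The operators $M$ and $A_j$, with erasures, are given by fixed elements of $\F$, which we denote by the same letters.

Write $\sigma_{n,1}$, $\sigma_{n,2}$ and $\kappa_n$ for the representations on the two networks and on $\Omega_n$. Fix an enumeration $x_1,x_2,\dots$ of the elements of $\F$ with coefficients in $\mathbb Q[\sqrt{-1}]$. Norms in $\kappa_n$ can be tested on cylinder functions. By Lemma \ref{lem: statistics}, we can therefore choose $N$ and an outcome for which (i)--(iii) hold, the erased edges of each type have measure at most $\eta$, and
\begin{equation}\label{eq: common}
\|\kappa_n(x_l)\|\le\|\sigma_{n,i}(x_l)\|+1/n\qquad(l\le n,\ i=1,2).
\end{equation}

It remains to define the relators. For an edge $e$ of $\Theta$, put $D_e=\{\pm1\}^m$ if $e$ is a $\rho$-edge, and $D_e=\{\pm1\}$ if it is a $\tau$-edge. Let $D_{n,1}=\prod_eD_e$. Give each edge of $Z$ over $e$ a \emph{voltage} in $D_e$:
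\begin{itemize}
\item the copy in layer $j\ge1$ changes the $j$th sign;
\item the copy in layer $0$ changes all $m$ signs;
\item a connector changes its single sign.
\end{itemize}
These voltages define a $D_{n,1}$-cover of $Z^\circ$. Subdividing gives a labelled cover $X_{n,1}$ of $U^\circ$. Similarly, let $D_{n,2}=\{\pm1\}^{\operatorname{Edges}(V)}$, let each edge of $V$ change its own sign, and let $X_{n,2}$ be the resulting cover of $V^\circ$. The characters of $D_{n,i}$ give the admissible signings of the $i$th kind.

By (iii), the removal of short cycles and the choice of forbidden labels, the graphs $X_{n,i}$ satisfy (SC) with the constants $k_n$. Let $G$ be the finitely generated group that they define.

\subsection{Step 3. The action on $\ell^p$}

\begin{Pro}\label{pro: walling}
The graphs $X_{n,i}$ have a weighted walling with $C=12\Lambda$, $a=1/r$ and $\sum_ia_i^p<\infty$.
\end{Pro}

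\begin{proof}
Fix a stage and drop $n$. For the second kind, we let $\Theta$ and $Z$ both stand for $V$.

\emph{The amplitudes.} Let $[t]_r=\max\{-r,\min\{r,t\}\}$. For $\xi,z\in\{\pm1\}^m$, put
$$F_\xi(z)=\frac1{2r}\Big[\sum_j\xi_jz_j\Big]_r.$$
Both $m$ and $r$ are even. So changing one sign of $z$ changes $F_\xi$ by $0$ or $1/r$. Changing all signs changes it by $2|F_\xi(z)|\le1$.

The multiset $I_0$ of nonzero values of $2|F_\xi(z)|$, as $\xi$ varies, does not depend on $z$. A sum of $m$ independent signs has absolute value less than $r$ with probability at most $r/\sqrt m=1/2$. So the value $1$ occurs in $I_0$ at least $2^{m-1}$ times. Let $(a_i)_{i\in I}$ consist of $\Lambda^l$ copies of $r^{-l}I_0$ for each $l\ge0$. By \eqref{eq: p},
$$\sum_ia_i^p\le2^m\sum_{l\ge0}(\Lambda r^{-p})^l<\infty.$$

\emph{The local walls.} Each local wall will belong to an edge $e$ of $\Theta^\circ$. On the unsubdivided cover, its function depends only on the coordinate $z\in D_e$. We extend the function to the subdivision by placing the whole increment along each path on one specified edge of that path.

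If $D_e=\{\pm1\}$, take the function $a_iz/2$ for every $i\in I$ and every position along the path over $e$.

Now let $e$ be a $\rho$-edge. The paths over it have length $\Lambda$ in layer $0$ and length $2$ in the other layers. For every position $t\in\{1,\dots,\Lambda\}$, every $l\ge0$ and every $\xi$, take $\Lambda^l$ copies of $r^{-l}F_\xi$. Place the increment at position $t$ in layer $0$, and at the position of the same parity in the other layers.

Every edge in layer $0$ then receives exactly the multiset $(a_i)$ of nonzero increments. An edge in another layer receives only the amplitudes $r^{-l-1}$. The multiplicity of $r^{-l-1}$ is the same for all such edges, and it is at most
$$\tfrac12\Lambda\cdot\Lambda^l\cdot2^m=2^{m-1}\Lambda^{l+1}.$$
This does not exceed its multiplicity in $(a_i)$. We supply each missing amplitude $a_i$, at each of the two positions, by the function $a_iz_1\cdots z_m/2$. Since $m$ is even, this function has no increment in layer $0$.

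The deck group permutes this indexed family of functions up to sign, and it acts freely on edges. We can therefore choose, equivariantly, an amplitude-preserving bijection between $I$ and the functions with nonzero increment on each edge. This defines local walls satisfying (W0).

A reduced path through two distinct edges of one local wall projects to a reduced path in $\Theta^\circ$ that uses $e$ twice. The girth of $\Theta^\circ$ exceeds $20\Lambda k$, so (W1) follows.

\emph{Separation.} Let $d(x,y)\ge12\Lambda k$ in one component. Move $x$ and $y$ along their subdivided edges to vertices $x',y'$ lying over vertices $\bar x,\bar y$ of $Z$. Every path from $x'$ to $y'$ crosses at least $10k$ unsubdivided edges. Let $\Delta\subseteq\Theta^\circ$ be the set of edges $e$ for which $x'$ and $y'$ have different coordinates in $D_e$. We claim that $\Delta$ contains a reduced path of length $10k$.

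This is clear if $\Delta$ contains a cycle, so suppose that it is a forest. Project a path from $x'$ to $y'$ to a mod $2$ chain $\zeta$ in $Z^\circ$. We will find a chain $\zeta'$ supported over $\Delta$ with the same boundary and total voltage. In the second kind, $\zeta'=\zeta$ works.

In the first kind, $\zeta$ contains exactly those connectors that lie over $\Delta$. Over each $\rho$-edge outside $\Delta$, it contains either all $m+1$ copies or none. Let $\theta$ be the set of $\rho$-edges outside $\Delta$ for which it contains all copies. Divide $[N]$ into \emph{clusters}, the connected components for the $\rho$-edges of $\Delta$. Call a cluster \emph{odd} if it contains an odd number of points of $\partial\theta$.

Contract the clusters in the forest $\Delta$, and attach two pendant edges at the images of $\bar x$ and $\bar y$. Sum the equation $\partial\zeta=\bar x+\bar y$ over a cluster, one layer at a time. It shows that the number of connector ends and pendant edges in each layer is odd for an odd cluster, and even otherwise. So an odd cluster has degree at least $m+1\ge3$, and every other cluster has even degree. The resulting forest has only two leaves, hence no vertex of degree at least $3$. Thus there are no odd clusters.

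It follows that $\partial\theta=\partial\theta'$ for some set $\theta'$ of $\rho$-edges of $\Delta$. Add all $m+1$ copies of the cycle $\theta+\theta'$ to $\zeta$. This changes neither the boundary nor the voltage, and gives the required $\zeta'$.

Since $Z\to\Theta$ is an immersion, the preimage of $\Delta$ is a forest. So $\zeta'$ is a simple path from $\bar x$ to $\bar y$. It lifts to a path from $x'$ to $y'$, and hence has at least $10k$ edges. Its image in $\Delta$ is reduced, which proves the claim.

A reduced path of length $10k$ in $\Theta^\circ$ is geodesic. At most $4k+8$ of its edges lie within distance $k+1$ of the images of $\bar x$ or $\bar y$, so at least $k$ edges remain. The local walls belonging to these edges stay farther than $k$ from $x$ and $y$. Their functions take the same values at $x,y$ as at $x',y'$.

Finally, each of these edges has a local wall separating $x'$ and $y'$ by at least $1/r$. If $D_e=\{\pm1\}$, use amplitude $1$. Otherwise let $z\ne z'$ be the two coordinates, and let $J=\{j:z_j\ne z'_j\}$. Choose $\xi$ so that the sums of $\xi_jz_j$ over $J$ and over its complement are $(2,0)$ if $|J|$ is even, and $(1,1)$ if $|J|$ is odd. Then $|F_\xi(z)-F_\xi(z')|\ge1/r$. This proves (W2).
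\end{proof}

\subsection{Step 4. The ghost projection}

Grade $\F$ by $G$, giving $e_j$ the trivial degree and $u_{y,w}$ the degree $w$. Form $E,E_1,E_2,E_0$ from the representations $\sigma_{n,i}$, as in Section \ref{sec: prelim}. Choose a continuous $f_1:[-1,1]\to[0,1]$ that equals $0$ on $[-1,1-\eps/2]$ and $1$ on $[1-\eps/4,1]$.

\begin{Pro}\label{pro: ghost}
The element $f_1(M)\in E$ is a ghost. Its image in $E_0$ is a projection with nonzero class in $K_0(E_0)$.
\end{Pro}

\begin{proof}
\emph{It is a ghost.} Given $\delta>0$, choose a polynomial $Q$ within $\delta$ of $f_1^2$ on $[-1,1]$. The components of $X_{n,i}$ embed in the Cayley graph, and their girths tend to infinity. So for large $n$, an unerased path of length at most $\deg Q$ has trivial label in $G$ only if it lifts to a closed path in $T$.

Hence $\sigma_{n,i}(Q(M)_e)$ is a multiplication operator. Its values are diagonal entries of $Q(M')$, where $M'$ is obtained from $M_T$ by erasing edges. Since $\|M'\|\le\|M_T\|<1-\eps$, these values have modulus at most $\delta$. Thus $\|\IE(f_1(M)^2)\|\le2\delta$ for every $\delta>0$.

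\emph{Its image is a projection.} Consider a component of $U^\circ$ or $V^\circ$. Since the components of $X_{n,i}$ embed, the labels of its based loops form a finite abelian subgroup of $G$, naturally isomorphic to the group of their voltages.

A spanning tree of the component conjugates both the labels and the voltages to the same cocycle with values in this subgroup. On the subgroup, $\lambda_G$ is a multiple of the regular representation, and every character extends to $D_{n,i}$. Up to multiplicities, $\tilde\sigma_{n,i}$ is therefore the direct sum of the twists of $\sigma_{n,i}$ by all admissible signings. In particular,
\begin{equation}\label{eq: trivial}
\|\sigma_{n,i}(x)\|\le\|\tilde\sigma_{n,i}(x)\|\qquad(x\in\F).
\end{equation}

It also follows that the first inequality in \eqref{eq: robust} holds in $E_1$ and the second in $E_2$. Both hold in $E_0$, where they give
$$(1-M)f(M)^2\le\eps/5.$$
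So the spectrum of $M$ in $E_0$ misses $[1-\eps/2,1-\eps/4]$, and $P=f_1(M)\in E_0$ is a projection.

\emph{Its class is nonzero.} Let $\T_n$ be the algebra of $(m+1)\times(m+1)$ matrices over the algebra of Lemma \ref{lem: Bernoulli} for $\Omega_n$. By \eqref{eq: common} and \eqref{eq: trivial}, the sequence $(\kappa_n)$ defines a homomorphism to $\prod\T_n/\bigoplus\T_n$ on both $E_1$ and $E_2$. It therefore induces a unital homomorphism
$$\kappa:E_0\to\prod_n\T_n\Big/\bigoplus_n\T_n.$$

By Lemma \ref{lem: Bernoulli}(1), the essential norm of $\kappa_n(M)$ is at most $\|M_T\|$. On the other hand, $\langle\kappa_n(M)1,1\rangle\ge1-\eta>1-\eps/4$. So $f_1(\kappa_n(M))$ is a compact positive operator of norm one. Since $\kappa(P)$ is a projection, it is represented by projections $P_n$ that are nonzero and of finite rank for large $n$.

If $[P]=0$, then $P\oplus1_l$ is Murray--von Neumann equivalent to $0\oplus1_l$ for some $l$. Lifting a partial isometry gives the same equivalence for $P_n$ over $\T_n$ when $n$ is large. This contradicts Lemma \ref{lem: Bernoulli}(2).
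\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Part (1) follows from Propositions \ref{pro: action} and \ref{pro: walling}. By Propositions \ref{pro: reduction} and \ref{pro: ghost}, the group $G$ is not $K$-exact. Part (2) then follows from Lemma \ref{lem: K-exact}.
\end{proof}

\section{Consequences for assembly maps}\label{sec: applications}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor: sharp}]
For $1\le p\le2$, the kernel $\|x-y\|_p^p$ on an $L^p$-space is conditionally negative definite. A group acting properly on such a space is therefore a-T-menable, and \cite{HK} applies. For $p>2$, use Theorem \ref{thm: main}. The action on $\ell^p(\W)$ has a permutation representation as its linear part. So it extends to a proper action on $L^p(\W\times[0,1])$, which is isometric to $L^p[0,1]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: properties}]
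Exact groups are $K$-exact by definition. So are $K$-amenable groups, by exactness of full crossed products and the five lemma. Hence $G$ is neither exact nor $K$-amenable. An orbit map coarsely embeds $G$ into $\ell^p$. So the coarse Baum--Connes conjecture holds by \cite{WXYZ}, and every $\mu_A$ is injective by \cite{KY}. By Theorem \ref{thm: main}, some $\mu_A$ is not surjective.
\end{proof}

\subsection{A remark on the exponent}

The hypothesis $p>2$ is used only in \eqref{eq: p}. The energy estimates are incompatible once the long edges have length at least a large multiple of $m$. On the other hand, changing all $m$ signs moves a typical $F_\xi$ about $\sqrt m$ times as far as changing one sign can move it. Walls with $p$-summable amplitudes can therefore accommodate long edges of length up to a multiple of $m^{p/2}$. For large $m$, the two requirements can be met together when $p>2$.

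\end{document}
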